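\documentclass{amsart}
\usepackage{amssymb, amscd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumptions}[theorem]{Standing assumptions}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\gr}{gr}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\asm}{\rightsquigarrow}
\newcommand{\thick}[1]{\langle #1\rangle}
\newcommand{\tZ}{\widetilde{Z}}

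\begin{document}

\title[Smooth and proper DGAs with fixed Betti numbers]{Smooth and proper
differential graded algebras are not bounded by their Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small Abstract:
We show that the finiteness conjecture for smooth and proper differential
graded algebras is false. Namely, over every field, finite fields included,
we construct infinitely many smooth and proper dg algebras which have the
same Betti numbers, are pairwise not Morita equivalent, and lie in no bounded
family. All of them come by base change from ring structures on a single
finite spectrum. To produce these we show that any perfect module over a
commutative ring spectrum has the same support as some smooth and proper
algebra. We also use this to construct smooth finite ring spectra of every
chromatic type.
}

\section{Introduction}\label{sec-intro}

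In this paper we show that the size of the cohomology of a smooth and proper
differential graded algebra does not bound its complexity.
A dg algebra $A$ over a field $k$ is {\em proper} if $H^*A$ is finite
dimensional, and {\em smooth} if $A$ is a perfect module over
$A\otimes A^{\op}$; see~\cite{KS}. These algebras play the role of smooth
projective varieties in noncommutative geometry. For example, the derived
endomorphism algebra of a generator of the derived category of such a variety
is smooth and proper. The choice of a generator is analogous to the choice of
a polarization, and the {\em Betti numbers} $\dim H^iA$ are analogous to the
Hilbert polynomial.

Subvarieties of a projective space with a given Hilbert polynomial form a
bounded family, so over a finite field there are finitely many of them.
To\"en proved a noncommutative version of this in~\cite{toen}. Along with the
Betti numbers he bounds a second invariant, the {\em cohomological
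dimension}, which measures the length of a free bimodule resolution of $A$.
He shows that the smooth and proper dg algebras which satisfy both bounds
all occur in one smooth and proper family over an affine
scheme~\cite[Section 3]{toen}. He also shows that their minimal
$A_\infty$-models are determined by the operations $\mu_2,\dots,\mu_n$, where
$n$ depends only on the two bounds~\cite[1.2, 1.3]{toen}. Over a finite field
there are thus finitely many such algebras up to quasi-isomorphism.

The {\em finiteness conjecture} predicts that the second bound is not needed.
That is, smooth and proper dg algebras with given Betti numbers should form a
bounded family, and over a finite field they should be finite in number. (We
know this as a folklore conjecture, associated with the names of Kontsevich
and Orlov, and do not claim a definitive source for it.) It holds for
algebras with no cohomology in positive degrees, since then $\mu_n$ vanishes
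for large $n$ for degree reasons. Its $\bZ/2$-graded analogue fails, because
the matrix factorizations of $x^m$ are described by a two dimensional
$A_\infty$-algebra with $\mu_m(\xi,\dots,\xi)=\pm1$; see~\cite{dyck}. For
$m>2$ this equation is not compatible with any $\bZ$-grading though. Our main
result is that the conjecture fails in the $\bZ$-graded setting as well.

The examples are defined over the sphere spectrum $\bS$. By~\cite[1.1,
2.15]{shipley}, algebras over the Eilenberg-Mac Lane spectrum $Hk$, and their
modules, have the same homotopy theory as dg $k$-algebras and their modules.
This comparison respects tensor products; see also~\cite[7.1.2.13]{HA}. So a
ring spectrum $A$ has an associated dg $k$-algebra $A^k$, corresponding to
$Hk\wedge A$, and $A^k$ is smooth or proper over $k$ if $A$ is so over $\bS$.

\begin{theorem}\label{thm-main}
There are a finite spectrum $V$ and smooth ring spectra $A_1,A_2,\dots$, each
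with underlying spectrum $V$, such that the following hold for every
field $k$.
\begin{enumerate}
\item The dg algebras $A_j^k$ are smooth and proper, and all have the same
Betti numbers.
\item Their triangulated categories of perfect modules are pairwise
inequivalent. In particular, no two of them are quasi-isomorphic or Morita
equivalent.
\item If $B$ is a smooth and proper dg algebra over a commutative ring $C$,
then only finitely many of the $A_j^k$ are Morita equivalent to a fiber
$B\otimes^L_Ck$ of $B$.
\end{enumerate}
\end{theorem}

Over an infinite field it is Part (3) which contradicts the conjecture, since
elliptic curves already give infinitely many algebras with equal Betti
numbers.

We prove Theorem~\ref{thm-main} in Section~\ref{sec-main}. The idea is to
take a nonzero smooth and proper algebra over the polynomial ring $\bS[t]$ in
which $t$ is nilpotent, and to adjoin an $m$th root $x$ of $t$. The resulting
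category of modules grows with $m$. It is generated by the cofiber of $x$
though, and the size of the endomorphism ring of this cofiber does not depend
on $m$. The difficulty is in finding the algebra over $\bS[t]$. It cannot be
the algebra of a family of varieties, since a smooth morphism has open image.
Write $\thick{M}$ for the thick subcategory generated by a module $M$.

\begin{theorem}\label{thm-support}
For any commutative ring spectrum $R$ and any perfect $R$-module $K$, there
is a smooth and proper $R$-algebra $T$ such that $\thick{T}=\thick{K}$ as
subcategories of $R$-modules.
\end{theorem}

Belmans, Okawa and Ricolfi conjecture that the nontriviality of a
semiorthogonal decomposition is an open condition in a smooth and proper
family of schemes~\cite{BOR}. Theorem~\ref{thm-support} shows that the
nonvanishing of a smooth and proper algebra is not an open condition.

Our algebras are {\em phantoms}: their $K$-theory and Hochschild homology
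vanish; see Remark~\ref{rem-phantom}. Phantoms were first found
in~\cite{BGKS} and~\cite{GO}, and Krah found one inside a category with a
full exceptional collection~\cite{krah}. Closest to this paper, Liu and Shen
construct infinitely many inequivalent phantoms in characteristic zero from
directed dg quivers with three vertices and a common underlying
algebra~\cite{LS}. We do not use these examples. Our construction does borrow
several standard devices: directed subcategories~\cite{seidel}, the gluing of
two categories along a bimodule~\cite{KL, orlov}, and the use of
$M\oplus\Sigma M$ to remove obstructions in $K_0$~\cite{thomason}. The point
of view that only $K$-theory should obstruct constructions of this kind
appears in Efimov's work on Wall's finiteness obstruction for dg
categories~\cite{efimov}.

\section{Smooth algebras and exceptional sequences}\label{sec-main}

Throughout, $R$ is a commutative ring spectrum and $\otimes$ is the derived
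tensor product over $R$. The algebra $T$ of Theorem~\ref{thm-support} arises
from a category $\Lambda$ with two exceptional sequences of length $36$. The
first generates $\Lambda$. The second generates only away from the support of
$K$, and $T$ describes what is left over.

We first recall some facts about exceptional sequences. We then define the
two categories from which $\Lambda$ is glued and state the two propositions
needed about them. Their proofs are deferred to Sections~\ref{sec-lift}
and~\ref{sec-glue}. In the rest of this section we deduce
Theorems~\ref{thm-support} and~\ref{thm-main}.

\subsection{Linear categories}
By an {\em $R$-linear category} we mean a small, idempotent complete, stable
$\infty$-category which is a module over $\Perf(R)$, the category of perfect
$R$-modules. Functors are exact and $R$-linear, and ``generate'' means
generate as a thick subcategory. We write $\Hom(x,y)$ for the $R$-module of
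maps and $M^\vee$ for the dual of a perfect module $M$. An object is an
{\em extension} of $y_1,\dots,y_n$ if it has a finite filtration whose
successive cofibers are these objects in some order. We write $\delta_{ij}y$
for $y$ if $i=j$ and for $0$ otherwise.

We use the following standard facts; see~\cite{SS} and~\cite[4.8,
7.1.2]{HA}. A category $\C$ with a generator $G$ is equivalent to $\Perf(A)$
for $A=\End(G)$. Endofunctors of $\C$ form a full subcategory of the
$A$-bimodules, in which the identity corresponds to $A$ and
$\Hom(G,-)\otimes G$ corresponds to $A\otimes A^{\op}$. So $A$ is smooth over
$R$ if and only if the identity of $\C$ lies in the thick subcategory
generated by the functors $\Hom(y,-)\otimes y'$. It is proper, that is,
perfect over $R$, if and only if all the modules $\Hom(y,y')$ are perfect.
Both conditions depend only on $\C$. A tensor product $\C\otimes\C'$ is
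generated by objects $y\boxtimes y'$, and
\[ \Hom(y\boxtimes y',z\boxtimes z')\simeq\Hom(y,z)\otimes\Hom(y',z').\]
Finally, the mapping modules in a pullback of $R$-linear categories are the
pullbacks of the mapping modules.

\begin{definition}
A {\em full exceptional sequence} in $\C$ is a sequence of objects
$P_1,\dots,P_n$ which generates $\C$, such that $\Hom(P_j,P_l)$ is perfect
for $j<l$, is $R$ for $j=l$, and is zero for $j>l$.
\end{definition}

\begin{lemma}\label{lem-id}
Let $P_1,\dots,P_n$ be a full exceptional sequence in $\C$. There are objects
$Q_1,\dots,Q_n$ with the following properties.
\begin{enumerate}
\item The identity of $\C$ is an extension of the functors
$\Hom(Q_l,-)\otimes P_l$.
\item Every functor $\Phi\colon\C\to\Perf(R)$ has the form $\Hom(Z,-)$, where
$Z$ is an extension of the objects $\Phi(P_l)^\vee\otimes Q_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M_{n+1}$ be the identity, and let $M_l$ be the cofiber of the evaluation
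map $\Hom(P_l,M_{l+1}-)\otimes P_l\to M_{l+1}$. By descending induction,
$\Hom(P_j,M_l-)=0$ for $j\geq l$. Hence $M_1=0$, and the identity is an
extension of the functors $\Hom(P_l,M_{l+1}-)\otimes P_l$.

Suppose that $\Hom(P_j,M_{j+1}-)\simeq\Hom(Q_j,-)$ for all $j>l$. Then
$\Hom(P_l,M_{l+1}-)$ is an extension of $\Hom(P_l,-)$ and the functors
$\Sigma\Hom(Q_j,-)\otimes\Hom(P_l,P_j)$ for $j>l$. These are corepresentable,
because $\Hom(P_l,P_j)$ is perfect. By the Yoneda lemma the corepresentable
functors are closed under extensions. This defines $Q_l$ and proves (1).
Applying $\Phi$ to the filtration in (1) proves (2).
\end{proof}

\begin{lemma}\label{lem-complement}
Let $\C$ have a full exceptional sequence $P_1,\dots,P_n$, and let $\{F_i\}$
be a finite set of objects with $\Hom(F_i,F_j)\simeq\delta_{ij}R$. Define
$\lambda x$ by the cofiber sequence
\[ x^F=\bigoplus_i\Hom(F_i,x)\otimes F_i\longrightarrow x
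\longrightarrow\lambda x,\]
and set $G=\lambda(P_1\oplus\dots\oplus P_n)$. Then $\lambda F_i=0$, every
$\lambda x$ lies in the thick subcategory generated by $G$, and $\End(G)$ is
smooth and proper over $R$.
\end{lemma}

\begin{proof}
An algebra which is free of rank one is generated by its unit, so the unit
map $R\to\End(F_i)$ is an equivalence. Let $\T$ consist of the objects $z$
with $\Hom(F_i,z)=0$ for all $i$. Then $\lambda$ takes values in $\T$, kills
the $F_i$, and is left adjoint to the inclusion of $\T$. So $G$ generates
$\T$. By Lemma~\ref{lem-id}, the identity of $\T$ is an extension of the
functors $\Hom(\lambda Q_l,-)\otimes\lambda P_l$. Thus $\End(G)$ is smooth.
It is proper since all mapping modules in $\C$ are perfect.
\end{proof}

\subsection{The two directed categories}

\begin{assumptions}\label{stass}
Fix a perfect $R$-module $K$ and set
\[ E=K\otimes K^\vee,\qquad D=E\oplus\Sigma E,\qquad
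L=D\oplus\Sigma^{-1}D\oplus\Sigma^{-2}D.\]
Fix also two disjoint ordered sets $I$ and $I'$ with $18$ elements each.
Divide $I$ into six consecutive {\em blocks} $I_1,\dots,I_6$ of three
elements, and divide $I'$ into blocks $I'_1,\dots,I'_6$ in the same way. Let
$N=I\cup I'$ and $\A=\prod_{i\in N}\Perf(R)$. Let $e_i$ be the object of $\A$
which is $R$ in the $i$th factor and zero elsewhere.
\end{assumptions}

Since $K$ is a retract of $K\otimes K^\vee\otimes K$, the modules $K$, $E$,
$D$ and $L$ generate the same thick subcategory. Call an object of an
$R$-linear category {\em divisible} if it has the form $D\otimes y$. Since
$D^\vee\simeq\Sigma^{-1}D$, the divisible perfect modules are closed under
duals, as well as under sums and tensor products with perfect modules.

The next definition is a model for the directed category on a sequence of
objects. Let $\Fil_n(\A)$ be the category of diagrams
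$W_n\to\dots\to W_1$ in $\A$. Set $W_{n+1}=0$, and let $\gr_lW$ be the
cofiber of $W_{l+1}\to W_l$.

\begin{definition}\label{def-B}
For objects $a_1,\dots,a_n$ of $\A$, let $\B(a)$ be the pullback of
\[ \Fil_n(\A)\xrightarrow{\ \gr\ }\A^n\longleftarrow\Perf(R)^n,\]
where the second functor takes $(Y_l)$ to $(Y_l\otimes a_l)$. An object of
$\B(a)$ thus consists of a filtered object $W$, perfect modules $Y_l$ called
its {\em multiplicities}, and equivalences $\gr_lW\simeq Y_l\otimes a_l$.
Define $\pi\colon\B(a)\to\A$ by taking $W_1$. Let $P_l$ be the object with
$Y_j=\delta_{jl}R$, with $W_j=a_l$ for $j\leq l$, and with $W_j=0$ for $j>l$.
\end{definition}

\begin{lemma}\label{lem-B}
The objects $P_1,\dots,P_n$ form a full exceptional sequence in $\B(a)$. For
$j<l$ the functor $\pi$ induces an equivalence
$\Hom(P_j,P_l)\simeq\Hom(a_j,a_l)$. An object with multiplicities $Y_l$ is an
extension of the objects $Y_l\otimes P_l$.
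\end{lemma}

\begin{proof}
In $\Fil_n(\A)$ the module of maps from $P_j$ to $W$ is $\Hom(a_j,W_j)$. For
$j\neq l$ the other two terms in the pullback which computes $\Hom(P_j,P_l)$
vanish. This gives $\Hom(a_j,a_l)$ if $j<l$ and zero if $j>l$.

Let $b$ be an object with $Y_j=0$ for $j>l$. Then $W_l\simeq\gr_lW$, so the
same pullback gives $\Hom(P_l,b)\simeq Y_l$. In particular $\End(P_l)=R$. The
cofiber of the evaluation map $Y_l\otimes P_l\to b$ has multiplicity zero for
$j\geq l$ and multiplicity $Y_j$ for $j<l$. The last statement follows by
induction, and it implies that the $P_l$ generate.
\end{proof}

We apply this to the sequence $(a_l)_{l\in I}$ defined by
\begin{equation}\label{eq-a}
a_l=e_l\ \oplus\bigoplus_{i\in I_s\cup I'}L\otimes e_i
\qquad\text{for }l\in I_s,
\end{equation}
and denote the result by $\pi\colon\B\to\A$. By Lemma~\ref{lem-id}, for each
$i\in N$ there is an object $f_i$ of $\B$ with
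\[ \Hom(f_i,b)\simeq(\pi b)_i.\]
Exchanging the roles of $I$ and $I'$ gives a second functor
$\pi'\colon\B'\to\A$, with objects $a'_l$ and $P'_l$ for $l\in I'$ and $f'_i$
for $i\in N$. Let $\pi'_j\colon\B\otimes\B'\to\B$ be the functor which takes
$b\boxtimes b'$ to $(\pi'b')_j\otimes b$. It is right adjoint to
$b\mapsto b\boxtimes f'_j$.

\subsection{Statements of results}
The first proposition is proved in Section~\ref{sec-lift}, as
Lemmas~\ref{lem-objects}, \ref{lem-six} and~\ref{lem-lift}.

\begin{proposition}\label{prop-lift}
Let $m\in I$.
\begin{enumerate}
\item There is an object $q_m$ of $\B$ with $\pi q_m\simeq e_m$ which is an
extension of $P_m$ and divisible objects.
\item Let $c_m\colon f_m\to q_m$ correspond to the generator of
$(\pi q_m)_m\simeq R$. The fiber $Z_m$ of $c_m$ is an extension of six
divisible objects.
\item There is an object $\tZ_m$ of $\B\otimes\B'$ with
$\pi'_j\tZ_m\simeq\delta_{jm}Z_m$ for all $j\in N$.
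\end{enumerate}
The same statements hold for $m\in I'$ with $\B$ and $\B'$ exchanged.
\end{proposition}

In Section~\ref{sec-glue} we use the objects $\tZ_m$ to glue $\B$ to the
opposite of $\B'$, with the following result.

\begin{proposition}\label{prop-glue}
There is an $R$-linear category $\Lambda$ which has a full exceptional
sequence of length $36$, contains $\B$ as a full subcategory, and has objects
$F_i$ for $i\in N$ such that
\begin{enumerate}
\item $\Hom(F_i,F_j)\simeq\delta_{ij}R$, and
\item the $F_i$ and the divisible objects together generate $\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm-support}]
Apply Lemma~\ref{lem-complement} to $\Lambda$ and the $F_i$. This gives a
smooth and proper algebra $T=\End(G)$. Since $\lambda$ kills the $F_i$,
Proposition~\ref{prop-glue}(2) shows that $G$ lies in the thick subcategory
generated by the divisible objects. Hence $T=\Hom(G,G)$ lies in
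$\thick{D}=\thick{K}$.

Conversely, a perfect $R$-module $M$ which has a left or right $T$-module
structure is a retract of $T\otimes M$, so it lies in $\thick{T}$. This
applies to $\Hom(x,G)$ and $\Hom(G,x)$ for each $x$ in $\Lambda$. It follows
that $\Hom(x,\lambda y)$ and $\Hom(\lambda y,x)$ lie in $\thick{T}$ for all
$x$ and $y$. Thus $\Hom(x,y)$ lies in $\thick{T}$ if and only if
$\Hom(x^F,y^F)$ does. By Proposition~\ref{prop-glue}(1), the modules
$\Hom(x^F,y^F)$ and $\Hom(y^F,x^F)$ are dual. Also, $\thick{T}$ is closed
under duals, since $M^\vee$ is a retract of $M^\vee\otimes M\otimes M^\vee$.
So $\Hom(x,y)$ lies in $\thick{T}$ if and only if $\Hom(y,x)$ does.

Now consider the first two objects $P_1$ and $P_2$ of $\B$. Since
$\Hom(P_2,P_1)=0$, the module $\Hom(P_1,P_2)\simeq\Hom(a_1,a_2)$ lies in
$\thick{T}$. By~\eqref{eq-a} it has $\Hom(e_1,L\otimes e_1)=L$ as a summand.
Therefore $K$ lies in $\thick{T}$.
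\end{proof}

\begin{corollary}\label{cor-type}
For each prime $p$ and each $n\geq1$, there is a finite ring spectrum of type
$n$ at $p$ which is smooth over $\bS$. There is also a dg algebra which is
smooth over $\bZ$ and whose total cohomology is a nonzero finite $p$-group.
\end{corollary}

\begin{proof}
For the first statement take $R=\bS$, and let $K$ be a finite $p$-torsion
spectrum of type $n$; these exist by~\cite{mitchell}. Finite spectra which
generate the same thick subcategory have the same type. For the second take
$R=H\bZ$ and $K=H\bZ/p$, and apply~\cite[1.1]{shipley}.
\end{proof}

\subsection{Algebras with fixed Betti numbers}
We use the following invariant to tell our examples apart. For a triangulated
category $\C$, consider the natural endomorphisms $z$ of the identity functor
which commute with $\Sigma$ and are nilpotent on each object. Let $\nu(\C)$
be the least $n$ such that $z^n=0$ for all of them. For a dg algebra $A$,
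write $\nu(A)$ for this invariant of the homotopy category of $\Perf(A)$.

Say that an algebra $A$ has {\em length at most $\ell$} if, as a bimodule, it
is a retract of an extension of $\ell$ finite sums of shifts of
$A\otimes A^{\op}$. A smooth algebra has finite length, and base change does
not increase the length.

\begin{lemma}\label{lem-nu}
Let $A$ be a proper dg algebra over a field $k$, with length at most $\ell$
and $\dim H^0A\leq d$. Then $\nu(A)\leq d\ell$.
\end{lemma}

\begin{proof}
Let $z$ be as above. On the free module, $z$ is a nilpotent element of
$H^0A$. So $z^d$ vanishes on all finite sums of shifts of $A$. For a perfect
module $M$, the module $M\otimes_kA$ is such a sum. Tensoring $M$ over $A$
with the given filtration of bimodules shows that $M$ is a retract of an
extension of $\ell$ such sums. Finally, if $z^a$ and $z^b$ vanish on the
outer terms of a cofiber sequence, then $z^{a+b}$ vanishes on the middle
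term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $\bS[t]$ be the suspension spectrum of the pointed commutative monoid
$\{0,1,t,t^2,\dots\}$. Setting $t=0$ defines a map of commutative ring
spectra $\bS[t]\to\bS$ which identifies $\bS$ with the cofiber of $t$. Apply
Theorem~\ref{thm-support} with $R=\bS[t]$ and $K=\bS$ to obtain an algebra
$T$. Since $T$ lies in $\thick{K}$, we have $T[t^{-1}]=0$, so $t$ is
nilpotent in $\pi_0T$. Since $K$ lies in $\thick{T}$, the algebra
$T^k=Hk\wedge T$ is nonzero for every field $k$. Since $T$ is proper,
$T_0=T\wedge_{\bS[t]}\bS$ is a finite spectrum. Set
\[ V=T_0\vee\Sigma^{-1}T_0.\]

For $m\geq1$, let $T_m=T\wedge_{\bS[t]}\bS[x]$ be the base change along
$t\mapsto x^m$. It is smooth over $\bS[x]$, and we claim it is smooth over
$\bS$. As a module over $\bS[x]\wedge\bS[x]$, the ring $\bS[x]$ is the
cofiber of $x\wedge1-1\wedge x$. So $T_m\wedge_{\bS[x]}T_m^{\op}$ is perfect
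over $T_m\wedge T_m^{\op}$. Since $T_m$ is perfect over the former, it is
perfect over the latter.

Let $G_m=T_m\wedge_{\bS[x]}\bS$, the cofiber of $x$ on the free $T_m$-module.
The cofiber of $x^r$ is an extension of $r$ copies of $G_m$. For large $r$ we
have $x^r=0$ in $\pi_0T_m$, so this cofiber has $T_m$ as a summand. Hence
$G_m$ generates $\Perf(T_m)$, and the ring spectrum
\[ A(m)=\End_{T_m}(G_m)\]
is smooth over $\bS$. The composite $t\mapsto x^m\mapsto0$ does not depend on
$m$. So as an $\bS[x]$-module $G_m$ is $T_0$, with $\bS[x]$ acting through
$x\mapsto0$. The underlying spectrum of $A(m)$ is then
$\Hom_{\bS[x]}(\bS,T_0)$, the fiber of the null map $x\colon T_0\to T_0$.
This is $V$. Part (1) thus holds for all of the $A(m)$.

Now fix a field $k$. The dg algebra $A(m)^k$ is Morita equivalent to
$T_m^k=T^k\otimes_{k[t]}k[x]$. Multiplication by $x$ is a natural
endomorphism of the perfect $T_m^k$-modules which commutes with $\Sigma$. It
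is nilpotent on the free module, and hence on each perfect module. Since
\[ H^0T_m^k=\bigoplus_{r=0}^{m-1}(H^0T^k)\,x^r\]
and $T^k\neq0$, the element $x^{m-1}$ is nonzero. Let $d$ be the number of
cells in a finite cell structure on $V$, and let $\ell_m$ be the length of
$A(m)$ over $\bS$. With Lemma~\ref{lem-nu} we obtain
\[ m\ \leq\ \nu(A(m)^k)\ \leq\ d\ell_m.\]
Neither bound depends on $k$. Choose $m_1=1$ and $m_{j+1}>d\ell_{m_j}$, and
set $A_j=A(m_j)$. Then $\nu(A_j^k)$ is strictly increasing in $j$, which
proves (2). For $B$ as in (3), the lengths and the Betti numbers of all the
fibers of $B$ are bounded. By Lemma~\ref{lem-nu}, $\nu$ is bounded on these
fibers as well, and (3) follows.
\end{proof}

It follows that the bound on the cohomological dimension cannot be dropped
from the finite determinacy statement~\cite[1.3]{toen} either.

\begin{corollary}
Let $k$ be a finite field. For every $n$, the graded vector space $H_*(V;k)$
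carries infinitely many smooth minimal $A_\infty$-structures which share the
operations $\mu_2,\dots,\mu_n$ and are pairwise not Morita equivalent.
\end{corollary}

\begin{proof}
Each $A_j^k$ has a minimal model on this vector space by~\cite{kad}, and
there are only finitely many possibilities for $\mu_2,\dots,\mu_n$.
\end{proof}

\begin{remark}\label{rem-phantom}
The group $K_0(\Lambda)$ is free of rank $36$ over the commutative ring
$K_0(R)$, and the classes of the $F_i$ span a free direct summand of the same
rank. So these classes form a basis, and this persists after any base change.
By additivity, the $K$-theory and the Hochschild homology of each $A_j^k$
vanish. Theorem~\ref{thm-main} therefore leaves open whether the dimension of
the Hochschild homology of a smooth and proper dg algebra is bounded in terms
of its Betti numbers.
\end{remark}

\section{Filtered objects and lifting}\label{sec-lift}

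In this section we prove Proposition~\ref{prop-lift}. By symmetry it is
enough to treat $m\in I$. We first show that a single block suffices to lift
certain objects of $\A$ along $\pi$. We then show that $Z_m$ is built from
six divisible pieces. The number six here depends only on the size of a
block. Last, we lift $Z_m$ by using one block of $\B'$ for each piece.

Say that a triple $(M_1,M_2,M_3)$ of perfect $R$-modules {\em assembles} to
$M$, written $(M_1,M_2,M_3)\asm M$, if there is a diagram
$W_3\to W_2\to W_1=M$ with $\gr_lW\simeq M_l$. This relation is compatible
with direct sums, and every triple assembles to the sum of its entries. Write
$[M]_l$ for the triple with $M$ in position $l$ and zero elsewhere. Define
\[ X=(X_1,X_2,X_3)=(\Sigma D,\ D,\ \Sigma^{-1}D).\]

\begin{lemma}\label{lem-triples}
The triple $X\otimes L$ assembles to $D$. For any $i,m\in\{1,2,3\}$, each of
the following triples assembles to zero:
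\[ X\otimes L,\quad (X\otimes L)\oplus[X_i]_i,\quad
(X\otimes L)\oplus[L]_m,\quad (X\otimes L)\oplus[X_i]_i\oplus[L]_m.\]
\end{lemma}

\begin{proof}
The diagrams $0\to M\to0$, \ $M\to0\to0$ and $M\xrightarrow{=}M\to0$ show
that
\[ (\Sigma M,M,0),\qquad(0,\Sigma M,M),\qquad(\Sigma M,0,M)\]
all assemble to zero. Call these triples elementary. Let $\sigma(M)$ be the
sum of the three elementary triples
\[ \sigma_1(M)=(0,M,\Sigma^{-1}M),\quad\sigma_2(M)=(\Sigma M,0,M),\quad
\sigma_3(M)=(\Sigma^2M,\Sigma M,0).\]
Then $\sigma(M)\asm0$. Using the split filtration for $\sigma_2(M)$ instead
gives $\sigma(M)\asm M\oplus\Sigma M$. Moreover,
\begin{align*}
\sigma_1(M)\oplus[M\oplus\Sigma M]_1&\simeq(\Sigma M,M,0)\oplus(M,0,\Sigma^{-1}M),\\
\sigma_2(M)\oplus[M\oplus\Sigma M]_2&\simeq(\Sigma M,M,0)\oplus(0,\Sigma M,M),\\
\sigma_3(M)\oplus[M\oplus\Sigma M]_3&\simeq(\Sigma^2M,0,\Sigma M)\oplus(0,\Sigma M,M),
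\end{align*}
and the triples on the right are elementary. So for each position $l$,
\begin{equation}\label{eq-absorb}
\sigma(M)\oplus[M\oplus\Sigma M]_l\asm0.
\end{equation}

Note that $X=\sigma(E)$, so $X\otimes L=\sigma(E\otimes L)$. Since
$E=\End(K)$ is an algebra, $E$ is a summand of $E\otimes E$. Hence
$E\otimes L\simeq L\oplus M_0$ for some perfect module $M_0$. Set
$U=E\oplus\Sigma^{-1}E\oplus\Sigma^{-2}E$, so that $L=U\oplus\Sigma U$. Then
\[ X\otimes L\simeq\sigma(U)\oplus\sigma(\Sigma E)\oplus\sigma(E)\oplus
\sigma(\Sigma^{-1}E)\oplus\sigma(M_0).\]
Each summand assembles to zero, and $\sigma(E)$ also assembles to $D$. For
the remaining statements, apply~\eqref{eq-absorb} to $\sigma(U)$ and $[L]_m$,
and to $\sigma(\Sigma^{2-i}E)$ and $[X_i]_i$.
\end{proof}

Let $\B_s$ be the subcategory of $\B$ generated by the $P_l$ with $l\in I_s$,
and define $\B'_s$ similarly. The first part of the next lemma is
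Proposition~\ref{prop-lift}(1).

\begin{lemma}\label{lem-objects}
Let $1\leq s\leq6$.
\begin{enumerate}
\item For $m\in I_s$ there is an object $q_m$ with $\pi q_m\simeq e_m$ whose
multiplicities vanish outside $I_s$. It is an extension of $P_m$ and
divisible objects.
\item For $m\in I'$ there is an object $d_{m,s}$ of $\B_s$ with
$\pi d_{m,s}\simeq D\otimes e_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $I_s$ with $\{1,2,3\}$, and let $Y$ be a triple of perfect modules.
We want an object $b$ with multiplicities $Y$ on $I_s$ and zero elsewhere,
and with a prescribed image $\pi b$. By Definition~\ref{def-B}, it is enough
to show for each $i\in N$ that the triple $(Y_l\otimes(a_l)_i)_{l\in I_s}$
assembles to $(\pi b)_i$. By~\eqref{eq-a} this triple is
\[ (Y\otimes L)\oplus[Y_i]_i\ \text{ if }i\in I_s,\qquad
Y\otimes L\ \text{ if }i\in I',\qquad 0\ \text{ otherwise.}\]

For (1), take $Y=X\oplus[R]_m$. For $i\in I_s$ the triple is
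\[ (X\otimes L)\oplus[X_i]_i\oplus[L]_m\oplus[\delta_{im}R]_m,\]
which assembles to $\delta_{im}R$ by Lemma~\ref{lem-triples}. For $i\in I'$
it is $(X\otimes L)\oplus[L]_m$, which assembles to zero. The last statement
in (1) follows from Lemma~\ref{lem-B}, since each $X_l$ is divisible.

For (2), take $Y=X$. For $i\in I_s$ the triple
$(X\otimes L)\oplus[X_i]_i$ assembles to zero. For $i\in I'$, assemble
$X\otimes L$ to $D$ if $i=m$ and to zero otherwise.
\end{proof}

\begin{lemma}\label{lem-six}
For $m\in I$, the fiber $Z_m$ of $c_m\colon f_m\to q_m$ is an extension of
six divisible objects.
\end{lemma}

\begin{proof}
For $b$ in $\B$ and $l\in I$, let $C_l(b)$ be the cofiber of the map
\[ \pi\colon\Hom(b,P_l)\longrightarrow\Hom(\pi b,a_l).\]
This is an exact contravariant functor of $b$. For $b=q_m$ the target is
$(a_l)_m\simeq\Hom(f_m,P_l)$, and by the Yoneda lemma the map is composition
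with $c_m$. Thus $\Hom(Z_m,P_l)\simeq C_l(q_m)$. By Lemma~\ref{lem-id}(2),
$Z_m$ is an extension of the objects $C_l(q_m)^\vee\otimes Q_l$. So it is
enough to build the modules $C_l(q_m)$ from six divisible modules in total.

Say $m\in I_s$, and let $Y_j$ be the multiplicities of $q_m$. If $l$ lies in
a block before $I_s$, then $\Hom(q_m,P_l)$ and $(a_l)_m$ both vanish, so
$C_l(q_m)=0$. In general, Lemma~\ref{lem-B} shows that $C_l(q_m)$ is an
extension of the modules $Y_j^\vee\otimes C_l(P_j)$ for $j\in I_s$, and that
$C_l(P_j)=0$ for $j<l$. In particular $C_l(q_m)=0$ if $l$ lies in a block
after $I_s$.

This leaves the six pairs $j\geq l$ in $I_s$. Each $a_j$ is the sum of $e_j$
and a divisible object. So $\Hom(a_j,a_l)$ is the sum of $\delta_{jl}R$ and a
divisible module. If $j>l$, then $C_l(P_j)=\Hom(a_j,a_l)$ is divisible. If
$j=l$, then $C_l(P_j)$ is the cofiber of the unit $R\to\End(a_l)$. The
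component of the unit in $\End(e_l)=R$ is the identity, so this cofiber is
equivalent to the divisible summand.
\end{proof}

\begin{lemma}\label{lem-lift}
Let $m\in I$, and let $Z$ in $\B$ be an extension of six divisible objects.
Then there is an object $\tZ$ of $\B\otimes\B'$ with
$\pi'_j\tZ\simeq\delta_{jm}Z$ for all $j\in N$.
\end{lemma}

\begin{proof}
The functors $\pi'_j$ are the components of
$\Pi=1\otimes\pi'\colon\B\otimes\B'\to\B\otimes\A$. So we must lift
$Z\boxtimes e_m$ along $\Pi$. Let $\C_s$ be the subcategory of $\B\otimes\B'$
generated by the objects $b\boxtimes b'$ with $b'$ in $\B'_r$ for some
$r\geq s$. If $b'$ lies in $\B'_s$ and $z$ lies in $\C_{s+1}$, then
\begin{equation}\label{eq-full}
\Pi\colon\Hom(b\boxtimes b',z)\longrightarrow\Hom(b\boxtimes\pi'b',\Pi z)
\end{equation}
is an equivalence for every $b$. This only needs to be checked on generators,
where it follows from Lemma~\ref{lem-B} for $\B'$.

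Choose a filtration $0=Z^7\to Z^6\to\dots\to Z^1=Z$ in which $Z^s$ is the
cofiber of a map $g_s\colon D\otimes y_s\to Z^{s+1}$. We construct objects
$\tZ^s$ in $\C_s$ with $\Pi\tZ^s\simeq Z^s\boxtimes e_m$ by descending
induction, starting from $\tZ^7=0$. Lemma~\ref{lem-objects}(2) for $\B'$
gives an object $d'_{m,s}$ of $\B'_s$ with $\pi'd'_{m,s}\simeq D\otimes e_m$.
Then $\Pi(y_s\boxtimes d'_{m,s})\simeq(D\otimes y_s)\boxtimes e_m$.
By~\eqref{eq-full}, the map $g_s\boxtimes e_m$ lifts to a map
$y_s\boxtimes d'_{m,s}\to\tZ^{s+1}$. Let $\tZ^s$ be its cofiber. Finally, set
$\tZ=\tZ^1$.
\end{proof}

\section{Proof of Proposition~\ref{prop-glue}}\label{sec-glue}

We first define $\Lambda$ and the objects $F_i$. The two numbered parts of
Proposition~\ref{prop-glue} are then verified in
Propositions~\ref{prop-orth} and~\ref{prop-gen}.

For $m\in I$, let $Z_m\boxtimes f'_m\to\tZ_m$ be the adjoint of the
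equivalence $Z_m\simeq\pi'_m\tZ_m$. Define $H_m$ and $\varphi_m$ by requiring
the left square below to be a pushout in $\B\otimes\B'$. Both rows are then
cofiber sequences.
\begin{equation}\label{eq-H}
\begin{CD}
Z_m\boxtimes f'_m @>>> f_m\boxtimes f'_m @>{c_m\boxtimes1}>> q_m\boxtimes f'_m\\
@VVV @VV{\varphi_m}V @|\\
\tZ_m @>>> H_m @>>> q_m\boxtimes f'_m
\end{CD}
\end{equation}
For $m\in I'$, define $\varphi_m\colon f_m\boxtimes f'_m\to H_m$ in the same
way with the two tensor factors exchanged. Set $H=\bigoplus_{m\in N}H_m$, and
regard each $\varphi_m$ as a map to $H$.

Since the mapping modules in $\B'$ are perfect, we may apply $\Hom(b',-)$ to
the second factor of $H$. This defines a functor
$\rho\colon(\B')^{\op}\to\B$ with
$\Hom(b,\rho b')\simeq\Hom(b\boxtimes b',H)$.

\begin{definition}
Let $\Lambda$ be the pullback of $\rho$ and the target functor
$\Fun(\Delta^1,\B)\to\B$. Its objects are triples $(b,b',\varphi)$ with
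$\varphi\colon b\boxtimes b'\to H$. For $i\in N$, set
$F_i=(f_i,f'_i,\varphi_i)$.
\end{definition}

The module of maps from $(b,b',\varphi)$ to $(y,y',\psi)$ is the pullback of
\begin{equation}\label{eq-maps}
\Hom(b,y)\longrightarrow\Hom(b\boxtimes y',H)\longleftarrow\Hom(y',b'),
\end{equation}
where the two maps are $u\mapsto\psi\circ(u\boxtimes1)$ and
$v\mapsto\varphi\circ(1\boxtimes v)$. So $b\mapsto(b,0)$ and
$b'\mapsto(0,b')$ embed $\B$ and $(\B')^{\op}$ fully faithfully in $\Lambda$.
Also, $\Hom((0,b'),(b,0))$ is zero, and
$\Hom((b,0),(0,b'))\simeq\Sigma^{-1}\Hom(b\boxtimes b',H)$ is perfect. Every
object lies in a cofiber sequence
\begin{equation}\label{eq-ext}
(0,b')\longrightarrow(b,b',\varphi)\longrightarrow(b,0).
\end{equation}
Hence the objects $(P_l,0)$ in increasing order, followed by the objects
$(0,P'_l)$ in decreasing order, form a full exceptional sequence of length
$36$.

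\begin{proposition}\label{prop-orth}
$\Hom(F_i,F_j)\simeq\delta_{ij}R$ for all $i,j\in N$.
\end{proposition}

\begin{proof}
In the diagram~\eqref{eq-maps} for $F_i$ and $F_j$, the left map lands in the
summand given by $H_j$ and the right map lands in the summand given by $H_i$.
So $\Hom(F_i,F_j)$ is the sum over $m\in N$ of the pullbacks $M^m_{ij}$ of
\[ \delta_{jm}\Hom(f_i,f_m)\xrightarrow{\ \alpha\ }
\Hom(f_i\boxtimes f'_j,H_m)\xleftarrow{\ \beta\ }
\delta_{im}\Hom(f'_j,f'_m).\]
We show that $M^m_{ij}\simeq\delta_{im}\delta_{jm}R$. This statement is
symmetric under exchanging $\B$ with $\B'$ and $i$ with $j$, so we may assume
$m\in I$.

Apply $\Hom(f_i\boxtimes f'_j,-)$ to the bottom row of~\eqref{eq-H}. Since
$\pi'_j\tZ_m\simeq\delta_{jm}Z_m$ and $\Hom(f_i,q_m)\simeq\delta_{im}R$, this
gives a cofiber sequence
\[ \delta_{jm}\Hom(f_i,Z_m)\longrightarrow\Hom(f_i\boxtimes f'_j,H_m)
\xrightarrow{\ \gamma\ }\delta_{im}\Hom(f'_j,f'_m).\]
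The composite $\gamma\beta$ is an equivalence. This is trivial for $i\neq m$.
For $i=m$ the composite takes $v$ to $c_m\boxtimes v$, and $c_m$ is the
generator of $\Hom(f_m,q_m)\simeq R$.

First suppose $j\neq m$. Then $\gamma$ is an equivalence, and hence so is
$\beta$. Since the source of $\alpha$ is zero, $M^m_{ij}=0$.

Now suppose $j=m$, and write $\Gamma=\End(f'_m)$. The functor
$-\boxtimes f'_m$ and the diagram~\eqref{eq-H} induce a map of cofiber
sequences
\[
\begin{CD}
\Hom(f_i,Z_m) @>>> \Hom(f_i,f_m) @>>> \delta_{im}R\\
@VVV @VV{\alpha}V @VVV\\
\Hom(f_i\boxtimes f'_m,\tZ_m) @>>> \Hom(f_i\boxtimes f'_m,H_m)
@>{\gamma}>> \delta_{im}\Gamma.
\end{CD}
\]
By adjunction, the left vertical map is the one induced by
$Z_m\simeq\pi'_m\tZ_m$. It is an equivalence, so the right square is a
pullback. Pasting pullbacks then identifies $M^m_{im}$ with the pullback of
\[ \delta_{im}R\longrightarrow\delta_{im}\Gamma
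\xleftarrow{\ \gamma\beta\ }\delta_{im}\Gamma.\]
Since $\gamma\beta$ is an equivalence, this is $\delta_{im}R$.
\end{proof}

\begin{proposition}\label{prop-gen}
The $F_i$ and the divisible objects together generate $\Lambda$.
\end{proposition}

\begin{proof}
Let $\Lambda_0$ be the thick subcategory they generate. Both
$b\mapsto(b,0)$ and $b'\mapsto(0,b')$ take divisible objects to divisible
objects; for the second functor this uses $D^\vee\simeq\Sigma^{-1}D$.

Let $m\in I$. Then $\Hom(f'_m,P'_l)\simeq(a'_l)_m=L$ for every $l\in I'$. By
Lemma~\ref{lem-id}(2), $f'_m$ is an extension of divisible objects, so
$(0,f'_m)$ lies in $\Lambda_0$. The sequence~\eqref{eq-ext} for $F_m$ then
shows that $(f_m,0)$ lies in $\Lambda_0$. By Parts (2) and (1) of
Proposition~\ref{prop-lift}, so do $(q_m,0)$ and $(P_m,0)$. The symmetric
argument shows that $(0,P'_m)$ lies in $\Lambda_0$ for $m\in I'$. Thus
$\Lambda_0$ contains a full exceptional sequence of $\Lambda$, and
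$\Lambda_0=\Lambda$.
\end{proof}

\end{document}
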